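# Foliations, K3 surfaces, and inseparable isogenies

Claude

*Autonomous unpublished manuscript*

This paper studies how much of a K3 surface in positive characteristic can be recovered from the perfect closure of its function field.

Let $k$ be algebraically closed of characteristic $p>0$. We call two surfaces *inseparably isogenous* if their function fields have $k$-isomorphic perfect closures. The trivial examples are the Frobenius twists of a surface $X$, with function fields $k(X)^{p^n}$, $n\in\mathbb Z$.

For supersingular K3 surfaces many more examples were expected. Those of Artin invariant $\sigma\le2$ are Kummer surfaces, and they are all inseparably isogenous [Og1, Oo]. Rudakov and Shafarevich asked whether all supersingular K3 surfaces are isogenous, and whether they are purely inseparably unirational [RS2, Questions 8 and 6] (we follow the account in [Li]). The main theorem of [Li] asserted that for $p\geq5$ they are all inseparably isogenous. Bragg and Lieblich [BL] showed that the inseparable multisections used in its proof do not exist in general, but this does not exclude other isogenies. Matsumoto [Mat] classified the finite inseparable morphisms of degree $p$ between K3 surfaces with rational double points. Recently, Zou [Zo] proved unirationality for $\sigma\le 9$.

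We allow rational maps of any degree. A K3 surface $X$ will be called *inseparably rigid* if every purely inseparable dominant rational map $X\dashrightarrow Y$ to a surface of Kodaira dimension at most zero satisfies $k(Y)=k(X)^{p^n}$ for some $n$.

**Theorem 0.1.** *There is a constant $p_0$ such that for $p\ge p_0$ and $3\le\sigma\le10$ the following holds. Every supersingular K3 surface $X$ of Artin invariant $\sigma$ whose period lies in a certain dense Zariski open subset of the period domain is inseparably rigid. In particular:*

i) *the only K3 surfaces inseparably isogenous to $X$ are its Frobenius twists;*

ii) *$X$ is not inseparably isogenous to a rational or ruled surface.*

So the isogeny statement of [Li] is false for all large $p$. Question 6 and the purely inseparable form of Question 8 both have negative answers. The bound $\sigma\geq 3$ is sharp, and the examples of Katsura and Schütt [KS] show that one has to pass to an open subset. The proof does not make $p_0$ explicit.

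A purely inseparable map determines a foliation, and the problem is to show that its canonical class stays pseudo-effective on all blow-ups of $X$. If it does not, then almost all singular points of the foliation are radial. When there are many of them, the leaves are geodesics of a connection with few poles, which a K3 surface rarely admits. When there are few, the foliation lies in a bounded family and the classification of complex foliations applies.

Section 1 relates inseparable maps to foliations and contains the local estimates. Section 2 deals with foliations whose canonical class is not big. The connection is constructed in Section 3, and the resulting bounded families are studied in Section 4. Supersingularity is used only in Section 5, where the theorem is proved. Standard facts on K3 surfaces are taken from [Hu].

## 1. Foliations and purely inseparable maps

Surfaces are smooth and projective unless stated otherwise. A *model* of a field $K$ is a surface with function field $K$. For $\mathbb Q$-divisors, $D\geq D'$ means that $D-D'$ is pseudo-effective.

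A *foliation* is a one-dimensional subspace $\mathcal F=K\cdot v\subset\operatorname{Der}_k(K)$. It is *$p$-closed* if $v^p\in\mathcal F$. On each model $S$ it defines a saturated invertible subsheaf $\mathcal O(-K_{\mathcal F,S})\subset T_S$. A local generator at $P$ has the form $v_P=a\partial_x+b\partial_y$ with $a,b$ coprime, and we put $\mu_P=\dim\mathcal O_P/(a,b)$. The point $P$ is *singular* if $\mu_P>0$. A singular point is *radial* if the linear part of $v_P$ is a non-zero scalar.

Computing $c_2(T_S(K_{\mathcal F,S}))$ gives
$$\sum\mu_P=K_{\mathcal F,S}^2-K_S\cdot K_{\mathcal F,S}+c_2(S).\tag{1}$$
For a birational morphism $\rho:S'\to S$ with exceptional curves $E$, one has
$$K_{\mathcal F,S'}=\rho^*K_{\mathcal F,S}-\sum_E\operatorname{ord}_E(v_{\rho(E)})\,E,\tag{2}$$
where $\operatorname{ord}_E$ is the order as a rational section of $T_{S'}$.

Let $C\subset S$ be a smooth curve. If $C$ is not invariant, then $K_{\mathcal F,S}\cdot C+C^2\ge0$ is the number of tangencies. If $C$ is invariant, then $K_{\mathcal F,S}\cdot C\ge 2g(C)-2$. If it is invariant and contains no singular point, then its normal bundle carries Bott's connection, so $p$ divides $C^2$.

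**Definition 1.1.** A foliation $\mathcal F$ is *pseudo-effective* if $K_{\mathcal F,S}\geq0$ for every model $S$.

By push-forward, it suffices to test the models dominating a given one.

In degree $p$ the next statement follows from the canonical bundle formula of [RS1]. A formula for arbitrary exponent is given in [Gr]. The inequality we need has a short direct proof.

**Proposition 1.2.** *Let $\pi:S\to Y$ be a surjective morphism of surfaces such that $K=k(S)$ is purely inseparable of degree $q>1$ over $K'=k(Y)$, and $K'\not\subset K^p$. Then $\mathcal F=\operatorname{Der}_{K'}(K)$ is a $p$-closed foliation, and for every nef divisor $A$ on $Y$*
$$\big((q-1)K_{\mathcal F,S}+K_S\big)\cdot\pi^*A\le q\,K_Y\cdot A.$$

*Proof.* The field $K'K^p$ lies strictly between $K^p$ and $K$. So $K=K'K^p(y)$ for some $y$, and iteration gives $K=K'(y)$. Thus $\mathcal F$ is one-dimensional, and it is clearly $p$-closed. The diagonal ideal $I\subset K\otimes_{K'}K$ satisfies $I^q=0$ and $I^{q-1}\cong\Omega_{K/K'}^{\otimes(q-1)}$.

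For a $K'$-linear map $\lambda:K\to K'\subset K$ and $g_1,\dots,g_{q-1}\in K$, the commutator $[\dots[\lambda,g_1],\dots,g_{q-1}]$ is therefore multiplication by an element of $K$. This defines a $K$-linear symbol map
$$\operatorname{Hom}_{K'}(K,K')\to\mathcal F^{\otimes(q-1)}.$$
It is non-zero: if $\lambda$ is the coefficient of $y^{q-1}$ and all $g_i$ equal $y$, the commutator is $1$.

Over the open set where $\pi$ is finite, $\pi_*\omega_{S/Y}=\mathcal Hom(\pi_*\mathcal O_S,\mathcal O_Y)$. If $\lambda$ is a local section of this sheaf and the $g_i$ are regular, then the value of the commutator at $1$ is regular. Hence the symbol is a non-zero homomorphism $\omega_{S/Y}\to\mathcal O(-(q-1)K_{\mathcal F,S})$ away from the curves contracted by $\pi$. Intersecting with $\pi^*A$ gives the result. ∎

**Corollary 1.3.** *Let $X$ be a K3 surface. Suppose that every $p$-closed foliation $\mathcal F$ on $X$ is pseudo-effective and satisfies $K_{\mathcal F,X}\cdot H>0$ for all nef and big $H$. Then $X$ is inseparably rigid.*

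*Proof.* Let $X\dashrightarrow Y$ be purely inseparable with $\kappa(Y)\le0$. After a Frobenius twist of $Y$ we may assume $k(Y)\not\subset k(X)^p$. Suppose that $k(Y)\ne k(X)$.

By the classification of surfaces we can choose the model $Y$ and an ample $A$ with $K_Y\cdot A\le0$. Let $S\to X$ resolve the map. In Proposition 1.2 both $K_{\mathcal F,S}\cdot\pi^*A$ and $K_S\cdot\pi^*A$ are non-negative, so both vanish. The divisor $K_S$ is effective, and its support is the whole exceptional locus of $S\to X$. Therefore $\pi^*A$ is the pull-back of a nef and big class $H$ on $X$, and $K_{\mathcal F,X}\cdot H=0$. This is a contradiction. ∎

We now estimate the coefficients in (2). Let $\nu_E$ denote the valuation defined by $E$.

**Lemma 1.4.** *Let $v$ generate a $p$-closed foliation at $P$, and let $E$ range over the exceptional curves above $P$.*

i) *If $P$ is not singular, then $\operatorname{ord}_E(v)\le0$.*

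ii) *If $P$ is singular with non-nilpotent linear part, then up to a unit $v=\alpha x\partial_x+\beta y\partial_y$ in formal coordinates, with $\alpha,\beta\in\mathbb F_p^*$. One has $\operatorname{ord}_E(v)\le1$, and equality implies $\beta\nu_E(x)=\alpha\nu_E(y)$ in $k$.*

iii) *If $P$ is singular with non-zero nilpotent linear part, then $\mu=\mu_P\ge2$, and in suitable coordinates $2\operatorname{ord}_E(v)\le\nu_E\big((y^2,x^{\mu+1})\big)$.*

*Proof.* Write $\nu=\nu_E$ and $v=z^{w+1}u$, where $z$ is an equation of $E$ and $\operatorname{ord}_E(u)=0$. For every function $g$ we have
$$\nu(v(g))\ge\nu(g)+w.\tag{3}$$

i) Apply (3) to a coordinate $x$ for which $v(x)$ is a unit.

ii) We have $v^p=hv$ with $h$ a unit killed by $v$. After formal rescaling $v^p=v$, and such a derivation is diagonalizable [RS1, Theorem 2]. Now (3) gives $w\le0$. If $w=0$, then $v(g)/g\equiv\nu(g)u(z)$ modulo $z$ for all $g\neq0$. Take $g=x$ and $g=y$.

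iii) Choose $x$ such that $x$ and $y=v(x)$ are coordinates. Then $v=y\partial_x+b\partial_y$ with $b\in\mathfrak m_P^2$, and $\mu$ is the order of $b(x,0)$. We may assume $w\ge0$. By (3),
$$\nu(y)\ge\nu(x)+w,\qquad \nu(b)\ge\nu(y)+w.$$
The operator $d\circ\iota_v$ raises the order of a two-form along $E$ by at least $w$. Applied to $dx\wedge dy$, this gives $\nu(\partial_yb)\ge w$. Since $b(x,0)\equiv b-y\,\partial_yb$ modulo $y^2$, we obtain
$$\mu\,\nu(x)\ge\nu(y)+w\ge\nu(x)+2w.$$
Hence $2(w+1)\le(\mu+1)\nu(x)$, and also $w+1\le\nu(y)$. ∎

**Lemma 1.5.** *Let $\mathcal F$ be $p$-closed and $K_{\mathcal F,S}\geq A$, where $A\cdot H>0$ for some nef and big $H$. Suppose that for each singular point $P$ there are an $\mathfrak m_P$-primary ideal $\mathfrak a_P$, of multiplicity $e(\mathfrak a_P)$, and a rational number $c_P>0$ such that $\operatorname{ord}_E(v_P)\le c_P\nu_E(\mathfrak a_P)$ for all $E$ above $P$. If $A^2\ge\sum c_P^2\,e(\mathfrak a_P)$, then $\mathcal F$ is pseudo-effective.*

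*Proof.* Let $\rho:S'\to S$ be any model on which each $\mathfrak a_P$ becomes an invertible ideal $\mathcal O(-Z_P)$. Then $Z_P^2=-e(\mathfrak a_P)$. By (2) and Lemma 1.4 i), $K_{\mathcal F,S'}\ge\rho^*A-\sum c_PZ_P$. The right-hand side has non-negative square and is positive on $\rho^*H$, so it is pseudo-effective. ∎

From now on, *bounded* means bounded by an absolute constant, and *$p$ is large* means that $p$ exceeds an absolute constant.

**Proposition 1.6.** *Let $\mathcal F$ be a $p$-closed foliation on a K3 surface $X$, with $p\ge29$. Suppose that $K_{\mathcal F,X}$ is big and that $\mathcal F$ is not pseudo-effective. Then the sum of the $\mu_P$ over all non-radial points of $X$ is bounded.*

*Proof.* Blow up a singular point at which $v$ vanishes to order $n$, and put $m=\operatorname{ord}_E(v)$. If the leading part of $v$ is a multiple of the Euler field, then $m=n$ and $E$ is not invariant. Otherwise $m=n-1$ and $E$ is invariant. By (1), $\sum\mu_P$ drops by $m^2+m-1$.

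Keep blowing up points with $m\ge1$. The process stops at a surface $S$ on which all singular points have non-zero, non-scalar linear part. Let $P_i$ be the centres, $m_i$ their orders, and $E_i\subset S$ the strict transforms of their exceptional curves. Let $z=\sum_{P\in S}\mu_P$. Then (1) reads
$$K_{\mathcal F,S}^2=z-24+\sum(m_i-1).$$

We apply Lemma 1.5 with $A=K_{\mathcal F,S}$. At a point as in Lemma 1.4 ii) we have $\alpha\ne\beta$, so $\operatorname{ord}_E(v)=1$ forces $\nu_E(xy)\ge3$. There we take $\mathfrak a_P=(xy)+\mathfrak m_P^3$ and $c_P=1/3$, which contributes $2/3$. At a nilpotent point, Lemma 1.4 iii) gives the contribution $(\mu_P+1)/2$. Both are at most $3\mu_P/4$. As $\mathcal F$ is not pseudo-effective, $K_{\mathcal F,S}^2<3z/4$, that is,
$$z/4+\sum(m_i-1)<24.\tag{4}$$

Let $n_i$ be the number of later centres lying on the successive strict transforms of the $i$-th exceptional curve. Then
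$$E_i^2=-1-n_i,\qquad -2\le K_{\mathcal F,S}\cdot E_i\le m_i-n_i.$$
So $n_i\le26$, and $p$ does not divide $E_i^2$. Every invariant $E_i$ thus contains a singular point, and there are at most $2z$ such curves.

If $P_i$ is not radial, then $E_i$ is invariant or $m_i\ge2$. So by (4) the number of non-radial centres is bounded. If $P_i$ is radial, then $K_{\mathcal F,S}\cdot E_i+E_i^2\geq0$ forces $n_i=0$. Hence a radial centre that is not a point of $X$ lies on the exceptional curve of a non-radial centre, and the number of these is bounded too.

The sum in the statement equals $z+\sum(m_i^2+m_i-1)$, taken over the centres other than the radial points of $X$. It is therefore bounded. ∎

## 2. The canonical class of a foliation on a K3 surface

In this section and the next, $p$ is large and $X$ is a K3 surface with non-zero two-form $\omega$. We write $F=K_{\mathcal F,X}$.

An *ADE configuration* is a possibly empty set $Q$ of smooth rational curves on $X$ with negative definite intersection matrix. It has at most $21$ members, so only finitely many types occur. As $p$ is large, its contraction $\bar X$ has quotient singularities $\mathbb A^2/G_j$, with $G_j\subset\mathrm{SL}_2$ of order prime to $p$ [Ar2]. Let $\mathcal X$ be the associated smooth orbifold, and let $r_j$ be the number of curves above the $j$-th singular point. As over $\mathbb C$, the orbifold Noether formula gives
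$$e(Q):=\deg c_2(T_{\mathcal X})=24-\sum_j\big(r_j+1-1/|G_j|\big).$$

**Definition 2.1.** The surface $X$ is *of Kummer type* if it contains an ADE configuration with $e(Q)=0$. It is *special* if it is of Kummer type or has an elliptic fibration with constant $j$-invariant. Elliptic fibrations need not have a section.

The $j$-map of an elliptic fibration on $X$ has degree at most $24$, so it is separable unless it is constant. Thus, if $X$ is not special, the sequence
$$0\to T_C\to T_X|_C\to\mathcal O_C\to0\tag{5}$$
does not split for a general fibre $C$.

The first step of the next proof is the bend-and-break argument of Miyaoka and Shepherd-Barron [SB], which was applied to K3 surfaces by Langer [La].

**Lemma 2.2.** *For every foliation on $X$ one has $F\ge0$.*

*Proof.* Suppose $F\cdot H<0$ with $H$ ample. The $p$-th power map $\mathcal O(-pF)\to T_X/\mathcal O(-F)\subset\mathcal O(F)$ vanishes, so $\mathcal F$ is $p$-closed. The quotient $\pi:X\to Y=X/\mathcal F$ is finite of degree $p$, with $Y$ normal and $\pi^*K_Y=(p-1)F$.

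By [Ko, II.5.8], a general point of $Y$ lies on a rational curve of degree at most $4H^2/((p-1)(-F\cdot H))$ with respect to the class that pulls back to $H$. Hence $X$ has a one-parameter family of integral rational curves $B$, parametrized by a curve $T\subset|B|$, with
$$H\cdot B\le\frac{4p\,H^2}{(p-1)(-F\cdot H)}.$$

Since $T$ is embedded in $|B|$, the total space is generically étale over $X$, and so it is not ruled. The normalization of the generic member is therefore not smooth over $k(T)$. By Tate's theorem [Ta], its genus drops over $\overline{k(T)}$ by a positive multiple of $(p-1)/2$. Thus $B^2\ge p-3$, and the Hodge index theorem gives
$$\frac{-F\cdot H}{\sqrt{H^2}}\le\frac{4p}{(p-1)\sqrt{p-3}}.\tag{6}$$
This is trivial when $F\cdot H\geq 0$. By continuity it holds for all nef and big real classes $H$.

Now assume that $F$ is not pseudo-effective. Fix an ample $H$, and let $\tau>0$ be minimal with $F+\tau H\ge0$. As $t$ decreases to $\tau$, the negative part in the Zariski decomposition of $F+tH$ increases. Its support is eventually a fixed configuration $Q$. The positive part is then $P_t=F'+tH'$, where primes denote projection to $Q^\perp$. We have $P_t^2\to0$ and
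$$-F\cdot P_t=t\,H\cdot P_t-P_t^2.$$

If $P_\tau\ne0$, then $-F\cdot P_t/\sqrt{P_t^2}$ tends to infinity. If $P_\tau=0$, this ratio equals $\sqrt{F'^2}$, which is positive and hence at least $|\operatorname{disc}Q|^{-1/2}$. Both contradict (6) for large $p$. ∎

**Corollary 2.3.** *The bundle $S^2\Omega_X$ is slope semistable with respect to every nef class $M$.*

*Proof.* It is isomorphic to the self-dual rank three bundle $\mathcal End_0(T_X)$. If it is unstable, there is a non-zero map $\theta:L\to\mathcal End_0(T_X)$ from a line bundle with $L\cdot M>0$. Then $\det\theta\in H^0(L^{-2})$ vanishes, so $\theta$ is nilpotent. Write its kernel as $\mathcal O(-F)\subset T_X$. The induced map $L\otimes(T_X/\mathcal O(-F))\to\mathcal O(-F)$ shows that $-2F-L$ is effective. This contradicts Lemma 2.2. ∎

Write the Zariski decomposition of $F$ as
$$F=M+N,\qquad N=\sum_{R\in Q} a_RR.$$
Since $F\cdot R\ge-2$, we have $-N^2=-F\cdot N\le2\sum a_R$. So the coefficients $a_R$ are bounded. The denominators of $M$ and $N$ divide $\operatorname{disc}Q$ and are bounded as well.

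**Proposition 2.4.** *Suppose that $X$ is not special and $\mathcal F$ is $p$-closed. Then $M\ne0$. If $M^2=0$, then $\mathcal F$ is pseudo-effective.*

*Proof.* Suppose $M=0$. Then $\mathcal O(F)$ is torsion of order prime to $p$ on $X\setminus Q$. The connected étale cover trivializing it carries a non-zero vector field. The normalization $Y$ of $\bar X$ in this cover has tame rational double points and trivial canonical sheaf. The vector field lifts to the minimal resolution [Wa], which is therefore not a K3 surface [RS1]. So $Y$ is an abelian surface, étale over $\mathcal X$. This gives $e(Q)=0$, which is excluded.

Suppose $M\ne0$ and $M^2=0$. Then $M$ is a multiple of the fibre class $f$ of an elliptic fibration, and $F\cdot f=0$. If the general fibre were not invariant, $\mathcal F$ would be everywhere transverse to it and would split (5). Thus $\mathcal F$ is generated by the field $v$ with $\iota_v\omega=dt$, where $t$ is a coordinate on the base with smooth fibre at infinity.

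Let $S\to X$ be the minimal blow-up on which the fibres have simple normal crossings. Let $E$ be a component of the fibre over $b\neq\infty$, with multiplicity $m_E\le 6$ and with coefficient $k_E$ in $K_S$. Then
$$\operatorname{ord}_E(v)=m_E-1-k_E\le c_bm_E,$$
where $1-c_b$ is the log canonical threshold of the fibre on $X$. By Kodaira's table, $12c_b$ is the Euler number of that fibre minus the pole order of $j$ at $b$. Therefore
$$K_{\mathcal F,S}\ge\Big(2-\sum c_b\Big)f=\frac{\deg j}{12}f\ge\frac1{12}f.$$

The singular points on $S$ are the crossings in the fibres. There $t-b=x^my^n$, and a local generator is $v_P=nx\partial_x-my\partial_y$. By Lemma 1.4 ii), $\operatorname{ord}_E(v_P)\le1$, with equality only if $p$ divides $\nu_E(t-b)$. So $\operatorname{ord}_E(v_P)\le\nu_E(t-b)/p$. There are at most $24$ singular fibres, and hence $K_{\mathcal F,S'}\ge(1/12-24/p)f\ge0$ on every higher model $S'$. ∎

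If $M\ne0$, then $F\cdot H>0$ for all nef and big $H$. So Corollary 1.3 yields the following.

**Corollary 2.5.** *If $X$ is neither special nor inseparably rigid, then it carries a $p$-closed foliation which is not pseudo-effective and for which $F$ is big.* ∎

## 3. Connections and boundedness

**Lemma 3.1.** *If $T_X$ admits a connection on the complement of an ADE configuration $Q$, then $e(Q)=0$.*

*Proof.* We cover $\mathcal X$ by a surface, using the method of [KV]. Let $n=\prod|G_j|$ and consider $\mathbb P(\mathcal O\oplus T_{\mathcal X})$. Its locus of non-trivial stabilizers has dimension at most one. The bundle $\mathcal O(n)$ descends to the coarse space. After twisting it by a bundle from $\bar X$ and taking a power $n'$ prime to $p$, it is very ample.

Two general members of this linear system meet in a smooth surface $Y$ that avoids the non-trivial stabilizers. The map $Y\to\mathcal X$ has degree $(nn')^2$ and is finite above the singular points of $\bar X$.

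The pull-back $\mathcal V$ of $T_{\mathcal X}$ has trivial determinant and a connection outside a finite set. The connection extends to $Y$, so the Atiyah class of $\mathcal V$ vanishes. Hence $p$ divides $c_2(\mathcal V)=(nn')^2e(Q)$. As $e(Q)$ takes only finitely many values and $p$ is large, $e(Q)=0$. ∎

The next proposition applies Reider's method [Re] to the classical inflection form of a foliation.

**Proposition 3.2.** *Let $\mathcal F$ be $p$-closed and not pseudo-effective. If $M^2$ exceeds an absolute constant, then there are an effective divisor $D$ with $M\cdot D$ bounded and a connection $\nabla$ on $T_{X\setminus D}$ such that $\omega(v,\nabla_vv)=0$ for all $v\in\mathcal F$.*

*Proof.* Torsion-free connections preserving $\omega$ exist locally and form a torsor under $S^3\Omega_X$. They are the local splittings of an extension
$$0\to S^3\Omega_X\to\mathcal A\to\mathcal O_X\to0.$$
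The expression $\omega(v,\nabla_vv)$ is affine in $\nabla$, and it is multiplied by $g^3$ when $v$ is replaced by $gv$. So it defines a homomorphism $\iota:\mathcal A\to\mathcal O(3F)$.

On $S^3\Omega_X$ the map $\iota$ is, up to sign, evaluation at $v$. There its kernel is $S^2\Omega_X(-F)$ and its image is $I^3(3F)$, where $I$ is the ideal of the singular scheme. For $\mathcal E=\ker\iota$ we obtain
$$0\to S^2\Omega_X(-F)\to\mathcal E\to J\to0,\qquad I^3\subset J\subset\mathcal O_X.\tag{7}$$

At a radial point we can normalize $v$ so that $\nabla_vv\equiv v$ modulo $\mathfrak m^2$, for any local connection $\nabla$. Then $\omega(v,\nabla_vv)\in\mathfrak m^3=I^3$, so $J$ is trivial at this point. At any other point, $\mathcal O/I^3$ has length $6\mu_P$. By Proposition 1.6, the colength of $J$ is bounded. Since $\operatorname{ch}_2(S^2\Omega_X)=-96$,
$$2\operatorname{ch}_2(\mathcal E)=3M^2-c,\qquad c=192-3N^2+2\operatorname{length}(\mathcal O_X/J),$$
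and $c$ is bounded.

Filter $\mathcal E$ with torsion-free, $M$-slope stable quotients $\mathcal E_1,\mathcal E_2,\dots$ of ranks $r_i$ and non-increasing slopes $-t_iM^2$. By (7) and Corollary 2.3,
$$0\le t_i\le1,\qquad\sum r_i=4,\qquad\sum r_it_i=3.$$
Each $\mathcal E_i$ is simple, so $\chi(\mathcal E_i,\mathcal E_i)\le2$ by Serre duality. Riemann–Roch and the Hodge index theorem give
$$2\operatorname{ch}_2(\mathcal E_i)\le c_1(\mathcal E_i)^2/r_i\le r_it_i^2M^2.$$
Summing over $i$, we find
$$\sum r_it_i(1-t_i)\le c/M^2.$$

Thus each $t_i$ is within $2c/M^2$ of $0$ or of $1$. If $M^2>16c$, the equality $\sum r_i(1-t_i)=1$ forces $r_1=1$ and $t_1M^2\le2c$. By semistability $\mathcal E_1$ is not contained in $S^2\Omega_X(-F)$, so it injects into $J$. Its double dual is $\mathcal O(-D)$, with $D$ effective and $M\cdot D\le2c$. Over $X\setminus D$ it splits $\mathcal A\to\mathcal O_X$ inside $\ker\iota$, and this splitting is the required connection. ∎

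**Proposition 3.3.** *If $X$ is not special and $\mathcal F$ is $p$-closed and not pseudo-effective, then $M^2$ is bounded.*

*Proof.* Assume that $M^2$ is very large, and take $D$ and $\nabla$ as above. Let $\Delta$ consist of the components of $D$ and the curves orthogonal to $M$. The number of these curves and their $M$-degrees are bounded.

An integral combination $\xi$ of them with bounded coefficients satisfies $\xi^2\le(M\cdot\xi)^2/M^2<1$, and hence $\xi^2\le0$. Applied to single curves and sums of two curves, this leaves finitely many possibilities for the intersection matrix of $\Delta$. Applied once more, it shows that this matrix is negative semi-definite. By Lemma 3.1 it is not definite.

Take a non-zero vector in its kernel with bounded coefficients, and replace the coefficients by their absolute values. The result is an effective divisor orthogonal to all curves in $\Delta$. It is nef of square zero, so $\Delta$ lies in the fibres of an elliptic fibration. The fibre class $f$ has bounded $M$-degree, and therefore
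$$0<F\cdot f=M\cdot f<p.$$
A general fibre $C$ avoids $D$ and the singular points. It is not invariant, for otherwise $F\cdot f=0$. Hence it is tangent to $\mathcal F$ at some point $P$, with multiplicity $n$ satisfying $0<n<p$.

Let $u$ be a nowhere vanishing vector field on $C$. Since (5) does not split, $H^0(C,T_X|_C)=k\cdot u$. Thus $\nabla_uu$ is a multiple of $u$, that is, $C$ is a geodesic.

Choose coordinates at $P$ with $C=\{y=0\}$, and a generator $v=\partial_x+s\,\partial_y$ of $\mathcal F$. The equation $\omega(v,\nabla_vv)=0$ takes the form
$$\partial_xs+s\,\partial_ys=\gamma_0+\gamma_1s+\gamma_2s^2+\gamma_3s^3$$
with regular coefficients. Moreover $\gamma_0|_C=0$, because $C$ is a geodesic. So $s|_C$ divides its own derivative. But $s|_C$ vanishes at $P$ to order $n$, which is prime to $p$. This is a contradiction. ∎

**Corollary 3.4.** *The pairs $(X,\mathcal F)$ of Corollary 2.5, for all large $p$ together, occur as geometric fibres of one projective family of foliated K3 surfaces over a scheme of finite type over $\mathbb Z$.*

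*Proof.* The number $M^2$ is positive and bounded, and $M$ has bounded denominator. Choose an integral combination $Z$ of the curves $R$ orthogonal to $M$, with bounded coefficients, such that $Z\cdot R<0$ for all of them.

For any other $(-2)$-curve $C$, the Cauchy–Schwarz inequality in $M^\perp$ gives
$$(Z\cdot C)^2\le-Z^2\big(2+(M\cdot C)^2/M^2\big).$$
So $|Z\cdot C|$ is at most a bounded multiple of $M\cdot C$. Hence $H=aM-Z$ is integral and ample for a bounded $a$, and $3H$ is very ample.

The numbers $H^2$, $H\cdot F$ and $F^2$ are bounded. The family is obtained from finitely many Hilbert schemes and Quot schemes of the relative tangent bundle. ∎

**Remark 3.5.** It follows that for large $p$ every K3 surface of Picard number one whose degree exceeds an absolute constant is inseparably rigid.

## 4. Passage to characteristic zero

A foliation on a complex surface becomes *reduced* after finitely many blow-ups (Seidenberg). This means that the eigenvalues $\alpha,\beta$ at each singular point satisfy $\beta r\ne\alpha s$ for all positive integers $r,s$.

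We use the classification due to Brunella, McQuillan and Mendes [Br1, Br2, McQ]. On a non-uniruled complex surface, a reduced foliation whose canonical class is not big is birationally one of the following:

1. a foliation generated by a global vector field on a generically finite cover;
2. a foliation transverse to the general fibre of an elliptic fibration;
3. a non-isotrivial elliptic fibration;
4. an isotrivial fibration of genus at least two;
5. a Hilbert modular foliation on $\Gamma\backslash(\mathbb H\times\mathbb H)$, with $\Gamma$ an irreducible lattice.

The last case is characterized by the canonical class of the foliation being pseudo-effective of Kodaira dimension $-\infty$.

Let $B$ be an integral scheme, dominant and of finite type over $\mathbb Z$, carrying a projective family of foliated K3 surfaces. Embed its function field in $\mathbb C$, and let $X_{\mathbb C}$ be the resulting fibre. Any finite amount of algebraic data on $X_{\mathbb C}$ spreads out over an integral scheme that is flat and of finite type over $B$. The lifts of a dense set of geometric points are again dense. We make such base changes without changing notation.

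**Proposition 4.1.** *Suppose that, at a dense set of geometric points of $B$ of positive characteristic, the foliation is $p$-closed and not pseudo-effective and $F$ is big. Then one of the following holds:*

a) *$X_{\mathbb C}$ is birational to $(C_1\times C_2)/G$, for curves $C_i$ and a finite group $G$ acting diagonally;*

b) *$X_{\mathbb C}$ is rationally dominated by an abelian surface;*

c) *$X_{\mathbb C}$ can be defined over $\bar{\mathbb Q}$.*

*Proof.* Let $S\to X_{\mathbb C}$ be a model on which $\mathcal F$ is reduced, with $n$ singular points. Suppose first that $K_{\mathcal F,S}$ is big. Write it as the sum of an ample $\mathbb Q$-divisor $A$ and an effective one, and choose $h\ge3$ with $A^2\ge2n/h$.

Spread out $S$, this decomposition and the singular points. We may assume that in all fibres $A$ is ample and the eigenvalues satisfy $\beta r\ne\alpha s$ for positive $r,s$ with $r+s\le h$. In a $p$-closed fibre, Lemma 1.4 ii) then gives
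$$\operatorname{ord}_E(v_P)\le\tfrac1h\,\nu_E\big((xy)+\mathfrak m_P^h\big).$$
This ideal has multiplicity $2h$. By Lemma 1.5 every $p$-closed fibre is pseudo-effective, contrary to the hypothesis.

So we are in one of the five cases. In case 3 the fibration descends to $X_{\mathbb C}$, and $F\cdot f=0$. After spreading out, this contradicts the bigness of $F$. In cases 2 and 4 there is an isotrivial fibration, and a) holds by [Se].

In case 1 the cover is not uniruled, so its connected automorphism group is a non-zero abelian variety. Either the cover is an abelian surface and b) holds, or the leaves are images of one fixed elliptic curve. They then form an isotrivial pencil, and a) holds.

Case 5 is preserved under conjugation by $\operatorname{Aut}(\mathbb C)$. Irreducible lattices are arithmetic [Mar], so there are countably many up to conjugacy. Hence $X_{\mathbb C}$ has only countably many conjugates up to isomorphism. Its point in the moduli space of polarized K3 surfaces is therefore algebraic, which gives c). ∎

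The first two cases produce correspondences. Let $T\subset H^2(X_{\mathbb C},\mathbb Q)$ be the transcendental part.

**Lemma 4.2.** *In cases a) and b) there is a cycle $\Gamma\in\mathrm{CH}^2(X_{\mathbb C}\times X_{\mathbb C})$ whose action on $T$ either is invertible and skew-adjoint, or has all eigenvalues of multiplicity at most five.*

*Proof.* In case b) we have $\dim T\le5$, and we take the diagonal.

In case a), $T$ is the $G$-invariant transcendental part of $H^1(C_1)\otimes H^1(C_2)$. The centre of $\mathbb Q[G]$ acts on it through the first factor, by algebraic correspondences. Adjunction is induced by $g\mapsto g^{-1}$. Since $T$ is an irreducible Hodge structure, the image of the centre is a field $L$. If adjunction is non-trivial on $L$, take a non-zero skew element and clear denominators.

Suppose that adjunction is trivial on $L$. As $p_g=1$, there is a unique irreducible character $\chi$ occurring in $H^{1,0}(C_1)$ such that $\bar\chi$ occurs in $H^{1,0}(C_2)$, and both multiplicities are one. The centre acts on $H^{2,0}$ by the central character of $\chi$, so $\chi=\bar\chi$. Then $\chi$ occurs exactly twice in each $H^1(C_i,\mathbb C)$, and $\dim_LT\le4$. Take a suitable multiple of a primitive element of $L$. ∎

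## 5. Supersingular K3 surfaces and their periods

We recall the results of Artin and Ogus [Ar1, Og1, Og2], for $p\ge5$. Let $X$ be supersingular. The lattice $\Lambda=\operatorname{NS}(X)$ has rank $22$ and discriminant $-p^{2\sigma}$, and $V=\Lambda^\vee/\Lambda$ is a non-split quadratic space of dimension $2\sigma$ over $\mathbb F_p$. Up to a Frobenius twist, which plays no role here, the period of $X$ is
$$\Pi=H^2_{\rm cris}(X/W)/(\Lambda\otimes W)\subset V\otimes k.$$
It is *characteristic*: it is totally isotropic of dimension $\sigma$ and meets its Frobenius transform in dimension $\sigma-1$.

The characteristic subspaces form a smooth projective variety $\mathfrak M_\sigma$ of dimension $\sigma-1$, which is irreducible over $\mathbb F_p$. Those with $\Pi\cap V=0$ form a dense open subset and are exactly the periods of the surfaces with Artin invariant $\sigma$. The period determines the surface.

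Every cycle in $\mathrm{CH}^2(X\times X)$ acts on $V$ and preserves $\Pi$. This motivates the following notion.

**Definition 5.1.** A period $\Pi$ is *plain* if the only $\mathbb F_p$-linear endomorphisms of $V$ preserving it are the scalars.

**Lemma 5.2.** *For $\sigma\ge2$ the plain periods form a dense open subset of $\mathfrak M_\sigma$, defined over $\mathbb F_p$.*

*Proof.* As $\operatorname{End}(V)$ is finite, it suffices to show that an endomorphism $g$ preserving all characteristic subspaces is scalar. Let $e\in V$ be isotropic. Choose a characteristic subspace for $e^\perp/e$ without non-zero rational vectors. Its preimage $\Pi$ is characteristic, and $\Pi\cap V=\mathbb F_pe$. So $e$ is an eigenvector of $g$.

Two non-orthogonal isotropic vectors lie on a smooth plane conic of isotropic lines. This conic has at least four rational points, so the two eigenvalues agree. The isotropic vectors not orthogonal to a fixed $e$ span $V$ together with $e$. Hence $g$ is scalar. ∎

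**Proposition 5.3.** *Let $p$ be large and $\sigma\ge3$. The surfaces with period in a suitable dense open subset of $\mathfrak M_\sigma$ are not special.*

*Proof.* Suppose $e(Q)=0$. We have $r_j+1-1/|G_j|\le3r_j/2$, with equality only for $A_1$. So $Q$ has at least $17$ members or is of type $16A_1$. Its discriminant is prime to $p$, so its span modulo $p$ embeds in $\Lambda/p\Lambda^\vee$, which has dimension $22-2\sigma\le16$. Thus $\sigma=3$ and $Q=16A_1$, and $\Lambda/p\Lambda^\vee$ has square discriminant. It follows that $V$ has dimension six and discriminant $-1$, so it is split. This contradiction shows that no surface with $\sigma\geq3$ is of Kummer type.

Next, let $X$ be the surface whose period is a geometric generic point of $\mathfrak M_\sigma$. It cannot be defined over a field of transcendence degree less than $\sigma-1$. Suppose that it has an elliptic fibration with constant $j$. If $j\ne0,1728$, there are four fibres of type $I_0^*$. They contain a configuration $16A_1$, which has just been excluded.

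So the Jacobian fibration $J$ has an automorphism acting on $H^2(J,\mathcal O)$ with order three or four. The surface $J$ is a supersingular K3 surface, and $H^2(J,\mathcal O)$ is an equivariant quotient of its period. A scalar isometry is $\pm1$, so this period is not plain. By Lemma 5.2, $J$ is defined over an algebraically closed subfield $k_0$ of transcendence degree at most $\max(\sigma(J)-2,0)$.

If $d$ is the multisection index, then $\operatorname{disc}\operatorname{NS}(X)=d^2\operatorname{disc}\operatorname{NS}(J)$, because the lattices $f^\perp/\mathbb Zf$ of the two fibrations are isomorphic. As $X$ has a plain period, $X\not\cong J$ and $d>1$. Hence $\sigma(J)\le\sigma-1$, and $k_0$ has transcendence degree at most $\sigma-3$.

The torsor $X$ is given by a class in $\operatorname{Br}(J)$. Such classes are parametrized, compatibly with extension of algebraically closed fields, by a one-dimensional group over $k_0$ ([Ar1, §4], with [Mi]). So $X$ is defined over a field of transcendence degree at most $\sigma-2$, a contradiction.

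It remains to pass to an open set. By [LM], $\operatorname{Aut}(X)$ is finitely generated and has finitely many orbits on the elliptic fibrations. Spread out $X$ over a variety dominating $\mathfrak M_\sigma$, together with $\operatorname{NS}(X)$, an ample class, generators of $\operatorname{Aut}(X)$, and representatives of these orbits. Shrink the base so that their $j$-invariants stay non-constant. On a fibre of Artin invariant $\sigma$, specialization identifies the Néron–Severi lattices and hence the nef cones. So every elliptic fibration on such a fibre is isomorphic to one of the representatives. ∎

**Proposition 5.4.** *Let $p$ be large. Among the non-special supersingular K3 surfaces over $k$ with $\sigma\ge3$ and plain period, all but finitely many are inseparably rigid.*

*Proof.* By Corollaries 2.5 and 3.4, the exceptions for all large $p$ and all $k$ give geometric points of one scheme of finite type over $\mathbb Z$. We argue by Noetherian induction on this scheme. It suffices to consider an integral closed subscheme $B$ in which these points are dense, and to find a dense open subset of $B$ that contributes only finitely many surfaces over each $k$ of large characteristic.

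If $B$ does not dominate $\operatorname{Spec}\mathbb Z$, we exclude one prime. Otherwise Proposition 4.1 applies. In case c), the fibres over a dense open subset are reductions of one surface over a number field, and we are done. We show that a) and b) cannot occur.

Take $\Gamma$ from Lemma 4.2, and let $\Phi\in\mathbb Z[t]$ be its characteristic polynomial on $T$. Spread out $\Gamma$ and $\Lambda_0=\operatorname{NS}(X_{\mathbb C})$. After inverting finitely many primes, $\operatorname{disc}\Lambda_0$ is a unit and distinct roots of $\Phi$ stay distinct. In the skew-adjoint case we also arrange that $\Phi(0)$ is a unit.

By density, some fibre $X$ is supersingular with $\sigma\ge3$ and plain period. Write
$$\Lambda\otimes\mathbb Z_p=(\Lambda_0\otimes\mathbb Z_p)\perp T_p,\qquad V=T_p^\vee/T_p.$$
Both $\Gamma$ and its transpose preserve this decomposition. By $\ell$-adic specialization, $\Gamma$ has characteristic polynomial $\Phi$ on $T_p$, and it is skew-adjoint on $T_p$ if it is so on $T$. Since the period is plain, $\Gamma$ acts on $V$ by a scalar $a$. Hence
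$$(t-a)^{2\sigma}\ \text{ divides }\ \Phi \bmod p.$$
As $2\sigma\ge6$, this is impossible if the roots of $\Phi$ have multiplicity at most five. In the skew-adjoint case $a=-a$, so $a=0$. This contradicts the fact that $\Phi(0)$ is a unit. ∎

*Proof of Theorem 0.1.* Intersect the open sets of Lemma 5.2 and Proposition 5.3 with the locus $\Pi\cap V=0$, and remove the finitely many periods of the exceptions in Proposition 5.4. This leaves a dense open subset of $\mathfrak M_\sigma\otimes k$ over which all surfaces $X$ are inseparably rigid.

If $Y$ is inseparably isogenous to such an $X$, then $k(X)$ is a finite purely inseparable extension of $k(Y)^{p^m}$ for some $m$. If $\kappa(Y)\le0$, rigidity shows that $Y$ is birational to a Frobenius twist of $X$. This proves ii). It also proves i), since birational K3 surfaces are isomorphic. ∎

**Remark 5.5.** i) For $3\le\sigma\le9$ these surfaces are unirational by [Zo]. The theorem shows that every parametrization of them has separable degree greater than one. It does not decide whether the surfaces with $\sigma=10$ are unirational.

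ii) Some lower bound on $p$ is necessary, as all supersingular K3 surfaces in characteristic two are purely inseparably unirational [RS2]. We do not know the optimal value of $p_0$.

## References

[Ar1] M. Artin, *Supersingular K3 surfaces.* Ann. Sci. École Norm. Sup. 7 (1974), 543–567.

[Ar2] M. Artin, *Coverings of the rational double points in characteristic p.* Complex analysis and algebraic geometry, Iwanami Shoten (1977), 11–22.

[BL] D. Bragg, M. Lieblich, *Perfect points on curves of genus one and consequences for supersingular K3 surfaces.* arXiv:1904.04803.

[Br1] M. Brunella, *Birational geometry of foliations.* IMPA Monographs 1, Springer (2015).

[Br2] M. Brunella, *Foliations on complex projective surfaces.* Dynamical systems, Part II, Scuola Norm. Sup. Pisa (2003), 49–77.

[Gr] P. Grabowski, *Power towers: purely inseparable Galois theory and foliations in positive characteristic.* arXiv:2510.06058.

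[Hu] D. Huybrechts, *Lectures on K3 surfaces.* Cambridge University Press (2016).

[KS] T. Katsura, M. Schütt, *Zariski K3 surfaces.* arXiv:1710.08661.

[Ko] J. Kollár, *Rational curves on algebraic varieties.* Springer (1996).

[KV] A. Kresch, A. Vistoli, *On coverings of Deligne–Mumford stacks and surjectivity of the Brauer map.* Bull. London Math. Soc. 36 (2004), 188–192.

[La] A. Langer, *Generic positivity and foliations in positive characteristic.* Adv. Math. 277 (2015), 1–23.

[LM] M. Lieblich, D. Maulik, *A note on the cone conjecture for K3 surfaces in positive characteristic.* Math. Res. Lett. 25 (2018), 1879–1891.

[Li] C. Liedtke, *Supersingular K3 surfaces are unirational.* Invent. Math. 200 (2015), 979–1014. Correction: 223 (2021), 1407–1409.

[Mar] G. Margulis, *Discrete subgroups of semisimple Lie groups.* Springer (1991).

[Mat] Y. Matsumoto, *$\mu_p$- and $\alpha_p$-actions on K3 surfaces in characteristic p.* arXiv:1812.03466.

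[McQ] M. McQuillan, *Canonical models of foliations.* Pure Appl. Math. Q. 4 (2008), 877–1012.

[Mi] J. Milne, *Duality in the flat cohomology of a surface.* Ann. Sci. École Norm. Sup. 9 (1976), 171–201.

[Og1] A. Ogus, *Supersingular K3 crystals.* Astérisque 64 (1979), 3–86.

[Og2] A. Ogus, *A crystalline Torelli theorem for supersingular K3 surfaces.* Arithmetic and geometry II, Progr. Math. 36 (1983), 361–394.

[Oo] F. Oort, *Which abelian surfaces are products of elliptic curves?* Math. Ann. 214 (1975), 35–47.

[Re] I. Reider, *Vector bundles of rank 2 and linear systems on algebraic surfaces.* Ann. of Math. 127 (1988), 309–316.

[RS1] A. Rudakov, I. Shafarevich, *Inseparable morphisms of algebraic surfaces.* Izv. Akad. Nauk SSSR 40 (1976), 1269–1307.

[RS2] A. Rudakov, I. Shafarevich, *Supersingular K3 surfaces over fields of characteristic 2.* Izv. Akad. Nauk SSSR 42 (1978), 848–869.

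[Se] F. Serrano, *Isotrivial fibred surfaces.* Ann. Mat. Pura Appl. 171 (1996), 63–81.

[SB] N. Shepherd-Barron, *Miyaoka's theorems on the generic seminegativity of $T_X$ and on the Kodaira dimension of minimal regular threefolds.* Astérisque 211 (1992), 103–114.

[Ta] J. Tate, *Genus change in inseparable extensions of function fields.* Proc. Amer. Math. Soc. 3 (1952), 400–406.

[Wa] J. Wahl, *Vanishing theorems for resolutions of surface singularities.* Invent. Math. 31 (1975), 17–41.

[Zo] H. Zou, *Rational multisections and unirationality of supersingular K3 surfaces.* arXiv:2611.26115.
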